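# Exact chaos susceptibility and the onset of field chaos in the spin-glass phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the overlap $R$ between two copies of the Sherrington–Kirkpatrick model with the same couplings, one at zero field and one in a field $h$. At every positive temperature and every $h>0$ we prove that $\sqrt N R$ is asymptotically Gaussian, and we compute its variance $\chi$ from the two Parisi measures. Throughout the spin-glass phase $\chi$ diverges like $h^{-8/3}$, with an amplitude that we determine exactly. This proves the exponent predicted by Kondor and Ritort. We also prove that a vanishing field produces chaos if and only if $Nh^2\to\infty$. The proposed finite-size scaling in the variable $Nh^{8/3}$ therefore fails at large $N$.

## 1. Introduction

A weak magnetic field is expected to reorganize completely the equilibrium states of a spin glass. Kondor [1] studied this effect through the Gaussian fluctuations of the replica action. Starting from that propagator, Ritort [2] obtained $\chi\sim h^{-8/3}$ close to $T_c$ for the chaos susceptibility of the Sherrington–Kirkpatrick (SK) model. He inferred that the normalized overlap is a function of $Nh^{8/3}$. The same exponent appears in the constrained replica calculation of Franz and Ney-Nifle [3] and in the simulations of Billoire and Coluzzi [4]. More recently, Aguilar-Janita et al. [5] described fields of order $N^{-1/2}$ by reweighting the ultrametric tree, which points to the variable $Nh^2$.

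Rigorous work has mostly asked whether chaos occurs. Chatterjee [6] proved chaos in the couplings. Chen [7] proved chaos under a change of random field, with exponential bounds on overlaps of order one. Aronow and Lopatto [8] identified the limiting overlap array of the SK model and proved temperature chaos at zero field. These results do not determine the size of the fluctuations of the cross overlap. Limit laws for overlap fluctuations are known at high temperature [9] and at the critical point [10]. To our knowledge, not even the finiteness of $\chi$ had been proved below $T_c$.

Here we determine the limit law at all temperatures, with no perturbation added to the Hamiltonian. The cavity method gives a linear equation for the cross overlaps, and its iteration produces powers of the two Parisi matrices. The difficulty is to evaluate these powers against weights of order $1/N$. We do so by trading them for Chebyshev polynomials of the coupling matrix, whose quadratic forms concentrate exponentially.

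Section 2 contains the definitions and results. Section 3 treats a fixed field, and Section 4 treats small fields. We end with the questions that remain open.

## 2. A quantitative description of chaos

Let $W$ be an $N\times N$ matrix from the Gaussian orthogonal ensemble (GOE), with variances $(1+\delta_{ij})/N$. On $\{\pm1\}^N$ define

$$G_h(\sigma)=Z_h^{-1}\exp\Big(\frac\beta2\sigma^TW\sigma+\beta h\sum_i\sigma_i\Big).$$

Given $W$, draw independent replicas $\sigma^1,\sigma^2,\dots$ from $G_0$ and $\tau^1,\tau^2,\dots$ from $G_h$. We write $\langle\cdot\rangle$ for the thermal average and $\nu=\mathbb E\langle\cdot\rangle$ for the full average. The overlaps are

$$P_{ab}=\frac{\sigma^a\cdot\sigma^b}N,\qquad Q_{ab}=\frac{\tau^a\cdot\tau^b}N,\qquad R_{ab}=\frac{\sigma^a\cdot\tau^b}N,\qquad R=R_{11}.$$

The chaos parameter of [2] is $r=\nu(R^2)/[\nu(P_{12}^2)\nu(Q_{12}^2)]^{1/2}$.

Let $\mu_h$ be the Parisi measure, and put

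$$x_h(q)=\mu_h([0,q]),\qquad q_h=\min\operatorname{supp}\mu_h,\qquad \lambda_h(q)=\beta\int_q^1x_h(s)\,ds .$$

**Theorem 1.** *Fix $\beta>0$ and $h>0$. Under $\nu$, the variable $\sqrt NR$ converges in law and in all moments to a centered Gaussian of variance*

$$\chi(\beta,h)=\int_0^1\!\!\int_0^1\frac{1+\lambda_0(p)\lambda_h(q)}{\big(1-\lambda_0(p)\lambda_h(q)\big)^3}\,dp\,dq<\infty. \tag{1}$$

**Theorem 2.** *For every $\beta>1$ the limit $\rho=\lim_{q\downarrow0}x_0(q)/q$ exists in $(0,\infty)$, and as $h\downarrow0$,*

$$\chi(\beta,h)\sim\frac{5\pi}2\Big(\frac23\Big)^{1/3}(\beta\rho)^{-5/3}\,h^{-8/3}. \tag{2}$$

*At the critical point, $\chi(1,h)\sim2\sqrt2/h$.*

Here and below, $\sim$ means that the ratio tends to one.

**Theorem 3.** *Let $\beta>1$ and $h=h_N\to0$. Then $r\to0$ if and only if $Nh_N^2\to\infty$.*

The integrand in (1) is Kondor's kernel at zero momentum. Theorem 3 gives $r\to0$ at every fixed positive value of $Nh^{8/3}$, so the scaling function proposed in [2] would have to vanish there.

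## 3. Chaos in a fixed magnetic field

### 3.1 What we use from mean-field theory

Let $\Phi(q,y)$ solve the Parisi equation, with primes denoting $y$-derivatives:

$$\partial_q\Phi=-\tfrac{\beta^2}2\big(\Phi''+x_h\Phi'^2\big),\qquad\Phi(1,y)=\log\cosh y .$$

Let $dY_q=\beta^2x_h\Phi'\,dq+\beta\,d\omega_q$ with $Y_0=\beta h$, where $\omega$ is a Brownian motion. Put $\Gamma(q)=\mathbb E\,\Phi'(q,Y_q)^2$. We use five known results.

**(A)** [9, 11] The limit of $N^{-1}\mathbb E\log Z_h$ is the minimum of $\log2+\Phi(0,\beta h)-\frac{\beta^2}2\int_0^1 qx(q)\,dq$ over distribution functions $x$. The minimizer $\mu_h$ is unique, hence weakly continuous in $h$. For every $x$, the function $\Phi$ is even in $y$, with $|\Phi'|\le1$ and $0<\Phi''\le1$. Each of its $y$-derivatives is uniformly bounded, and jointly continuous in the measure, $q$ and $y$.

**(B)** [12, Proposition 1] On $\operatorname{supp}\mu_h$ one has $\Gamma(q)=q$ and $\Gamma'(q)\le1$.

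**(C)** [13] The support of $\mu_h$ is an interval. For $\beta>1$ the support of $\mu_0$ is $[0,q_{\max}]$ with $q_{\max}>0$.

**(D)** [8, Theorems 1.1 and 1.2] For $h>0$ the array $Q$ converges in law to the Ruelle cascade array of $\mu_h$. This array is nonnegative and ultrametric, and it obeys the Ghirlanda–Guerra identities: given the overlaps of $n$ replicas, $Q_{1,n+1}$ has law $\frac1n(\mu_h+\sum_{c=2}^n\delta_{Q_{1c}})$. The array $P$ converges to the cascade array of $\mu_0$, with each replica multiplied by an independent sign.

**(E)** [7, Theorem 3] Let $\epsilon,\epsilon'$ be independent uniform sign vectors. Sample $\tau,\tau'$ with the same $W$, in the fields $(h\epsilon_i)$ and $(h\epsilon_i')$, and put $R'=\tau\cdot\tau'/N$. For $h,\eta>0$ one has $\nu(|R'|\ge\eta)\le Ce^{-cN}$. The theorem gives concentration around a constant, which is zero here by symmetry.

We draw two consequences. Itô's formula gives

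$$\begin{aligned}d\Phi'&=\beta\Phi''d\omega,\\ d\Phi''&=-\beta^2x_h\Phi''^2dq+\beta\Phi'''d\omega,\\ d\Phi'''&=-3\beta^2x_h\Phi''\Phi'''dq+\beta\Phi''''d\omega.\end{aligned} \tag{3}$$

Thus $\Gamma'=\beta^2\mathbb E\Phi''^2$. Since $\Phi''=1-\Phi'^2$ at $q=1$, (B) gives

$$\mathbb E\,\Phi''(q_h,Y_{q_h})=1-\Gamma(1)+\int_0^1x_h\Gamma'\,dq=1-\int q\,d\mu_h=\frac{\lambda_h(0)}\beta . \tag{4}$$

By (B) and Cauchy–Schwarz, $\lambda_h(0)\le1$. If $h>0$ then $\Gamma(0)>0$, so $q_h>0$ and $Y_{q_h}$ is a nondegenerate Gaussian. Equality would then force $\Phi''(q_h,\cdot)\equiv1/\beta$, which contradicts $|\Phi'|\le1$. Hence

$$0\le\lambda_0\le1,\qquad0\le\lambda_h\le\lambda_h(0)<1\quad(h>0). \tag{5}$$

In particular (1) is finite.

The second consequence is exponential chaos between zero field and field $h$. The gauge transformation $W_{ij}\to\epsilon_i\epsilon_jW_{ij}$ replaces the uniform field by $h\epsilon$ without changing the law of $R$. For even $l$, Cauchy–Schwarz gives

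$$\nu(R^l)=N^{-l}\,\mathbb E\big[\langle\sigma^{\otimes l}\rangle\cdot\mathbb E_\epsilon\langle\tau^{\otimes l}\rangle\big]\le\nu(R'^{\,l})^{1/2}. \tag{6}$$

Applying (E) at the level $\eta^2/4$, we get $\nu(|R|\ge\eta)\le2^{-l}+C\eta^{-l}e^{-cN/2}$. Taking $l$ close to a small multiple of $N$ yields, with new constants,

$$\nu(|R|\ge\eta)\le Ce^{-cN}. \tag{7}$$

### 3.2 Replica sums and the coupling matrix

We use a finite form of the $n\to0$ notation. Sum an expression over some replica indices, each running from $1$ to $n$. For large $n$ the thermal average of the sum is a polynomial in $n$. **A sum over replica indices will always mean the value of this polynomial at $n=0$.**

Concretely, if replicas $1,\dots,n_0$ of a system are already in use, then inside an average

$$\sum_cF(c)=\sum_{c=1}^{n_0}F(c)-n_0F(n_0+1).$$

Multiple sums follow by iterating this rule in any order. Each is a finite combination of ordinary averages, with coefficients independent of $N$. Matrix products such as $PRQ$ are understood in this way. If the exponent $H$ of a Gibbs measure depends on a parameter, then $\partial\langle F\rangle=\langle\partial F\rangle+\langle F\sum_c\partial H(\sigma^c)\rangle$.

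Consider one or two systems with weights $\exp(\frac\beta2v^TWv+V(v))$, where the potentials $V$ are independent of $W$. Let $v^c$ run over the replicas of all the systems. Define the Chebyshev polynomials by $\sum_kU_k(y)z^k=(1-zy+z^2)^{-1}$, and put

$$M_{ab}=\frac{v^a\cdot v^b}N,\qquad T^k_{ab}=\frac{v^a\cdot U_k(W)v^b}N .$$

The superscript on $T$ is a label, not a power. The $T^k_{ab}$ have bounded moments of all orders. Since $|U_k|\le k+1$ on $[-2,2]$, we have $|T^k_{ab}|\le k+2$ outside an event of exponentially small probability.

**Lemma 1.** *Let $f$ be a bounded function of the potentials and of a fixed set of replicas, with no explicit dependence on $W$. For any fixed finite product,*

$$\nu\Big(f\prod_lT^{k_l}_{a_lb_l}\Big)=\nu\Big(f\prod_l\beta^{k_l}(M^{k_l+1})_{a_lb_l}\Big)+o(1)\,\nu(|f|),$$

*uniformly in $f$. Consequently*

$$\nu\big(fT^{j+k+1}_{ab}\big)=\beta\,\nu\Big(f\sum_cT^j_{ac}T^k_{cb}\Big)+o(1)\,\nu(|f|). \tag{8}$$

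*Proof.* Let $S=\frac\beta N\sum_cv^c(v^c)^T$. Let $F(W)$ be a polynomial in the entries of $W$ whose coefficients are functions like $f$. Gaussian integration by parts gives

$$\nu(W_{ij}F)=\frac{1+\delta_{ij}}N\,\nu(\partial_{ij}F)+\nu(S_{ij}F).$$

Let $\tilde W$ be a GOE matrix independent of everything else. The functional $F\mapsto\nu(\tilde{\mathbb E}F(\tilde W+S))$ obeys the same recursion. By induction on the degree,

$$\nu(F(W))=\nu\big(\tilde{\mathbb E}F(\tilde W+S)\big).$$

Expanding the generating function in powers of $S$ gives

$$U_k(\tilde W+S)=\sum_{j+i_0+\dots+i_j=k}U_{i_0}(\tilde W)\,S\,U_{i_1}(\tilde W)\cdots S\,U_{i_j}(\tilde W).$$

The term $j=k$ is $S^k$, and it contributes $\beta^k(M^{k+1})_{ab}$ to $T^k_{ab}$.

Every other term contains a factor $v^c\cdot U_i(\tilde W)v^d/N$ with $i\ge1$. This factor tends to zero in every $L^p(\tilde W)$, uniformly in the two configurations. Indeed, polarization and rotation invariance reduce it to the entry $U_i(\tilde W)_{11}$. That entry tends to the semicircle average of $U_i$, which is zero.

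There are finitely many terms, so Hölder's inequality in $\tilde W$ proves the first claim. Applying it to both sides of (8) proves the second. ∎

### 3.3 A single system

Write $A^k_{ab}$ for $T^k$ between $\sigma^a$ and $\sigma^b$, and $B^k_{ab}$ for $T^k$ between $\tau^a$ and $\tau^b$. Define

$$w_k(h)=(k+1)\int_0^1\lambda_h(q)^k\,dq\ \ge0.$$

Because $\sum_k(k+1)^2z^k=(1+z)/(1-z)^3$, formula (1) reads

$$\chi=\sum_{k\ge0}w_k(0)\,w_k(h). \tag{9}$$

**Lemma 2.** *For fixed $h\ge0$, $k\ge0$ and $\eta>0$, one has $\nu(|B^k_{11}-w_k(h)|>\eta)\le Ce^{-cN}$. In particular, $A^k_{11}$ concentrates in the same way at $w_k(0)$.*

*Proof.* We first compute the mean. Lemma 1 for one system gives $\nu(B^k_{11})=\beta^k\nu((Q^{k+1})_{11})+o(1)$. The right side is the average of a fixed polynomial in finitely many overlaps, so we may evaluate its limit on the array in (D). At $h=0$ the signs cancel around each closed product.

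In that array put $\Pi^s_{ab}=1\{Q_{ab}>s\}$, so that $Q=\int_0^1\Pi^s\,ds$. For $s\le t<1$, ultrametricity gives $\Pi^s_{ac}\Pi^t_{cb}=\Pi^s_{ab}\Pi^t_{cb}$. The Ghirlanda–Guerra identities allow us to replace $\sum_c\Pi^t_{cb}$ by $x_h(t)$ whenever $c$ occurs in no other factor. Inside averages, therefore,

$$\Pi^s\Pi^t=x_h(s\vee t)\,\Pi^{s\wedge t}.$$

Thus $(\Pi^{s_0}\cdots\Pi^{s_k})_{11}$ averages to the product of the $x_h(s_i)$ with the smallest $s_i$ omitted. Integrating over $s_0,\dots,s_k$ shows that $\nu(B^k_{11})\to w_k(h)$.

For the concentration we condition on the configuration. A related conditioning argument, for the energy of a random field, appears in [14]. Let $\phi$ be a bounded Lipschitz function equal to $U_k$ on $[-3,3]$, and put $X=\tau\cdot\phi(W)\tau/N$ with $\tau=\tau^1$. Then $X=B^k_{11}$ outside an exponentially unlikely event. Also, $X$ is Lipschitz in $W$ for the Frobenius norm, uniformly in $N$ and $\tau$.

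Given $\tau$, the density of $W$ is proportional to

$$\exp\Big(-\frac N4\operatorname{tr}W^2+\frac\beta2\tau^TW\tau-\log Z_h(W)\Big). \tag{10}$$

Since $\log Z_h$ is convex, this law is uniformly log-concave with constant $N/2$. By the Bakry–Émery criterion [15], it satisfies a Poincaré inequality with constant $2/N$, and $X$ concentrates exponentially around $g(\tau)=\nu(X\mid\tau)$.

To compare $g(\tau)$ with $g(\bar\tau)$, interpolate the linear term in (10). The derivative of the mean of $X$ is its covariance with a linear function whose Lipschitz constant is at most $\beta\sqrt N|\tau-\bar\tau|$. The Poincaré inequality bounds this covariance by $C|\tau-\bar\tau|/\sqrt N$. The explicit dependence of $X$ on $\tau$ obeys the same bound. By permutation symmetry, $g$ is therefore a function of the magnetization per site, and it is Hölder continuous with exponent $1/2$, uniformly in $N$.

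It remains to see that the magnetization concentrates exponentially. The limiting free energy is convex in $h$. By (A) it is also an infimum of functions whose second derivatives in $h$ are at most $\beta^2$. Hence it is differentiable. The claim follows from Chernoff's bound and Gaussian concentration of $\log Z_h$ and $\log Z_{h\pm s}$, with $s$ small. ∎

### 3.4 The cavity equation for the cross overlap

Put $\delta_l=\nu\big((|R|+N^{-1/2})^l\big)$. Then

$$\delta_l\ge N^{-l/2},\qquad \delta_l/N\le\delta_{l+2},\qquad\delta_{l+1}=o(\delta_l), \tag{11}$$

where the last relation follows from (7). We say that a function of finitely many replicas has *order $l$* if it is bounded by $C(N^{-1/2}+\max|R_{cd}|)^l$, with the maximum over a fixed finite set. Its average is then $O(\delta_l)$.

The next lemma adapts Talagrand's cavity interpolation [9]. We interpolate only the correlation between the two systems, so every derivative brings a cross overlap.

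**Lemma 3.** *Let $\Psi$ be a monomial in entries of $P$ and $Q$, and let $m\ge2$. Then*

$$\nu(\Psi R_{ab}R^{m-1})=\beta^2\nu\big(\Psi\,(PRQ)_{ab}R^{m-1}\big)+\frac{m-1}N\nu\big(\Psi P_{a1}Q_{1b}R^{m-2}\big)+O(\delta_{m+1}).$$

*Inside matrix products, $R$ denotes the array $(R_{cd})$.*

*Proof.* Let $I=\{1\}$ or $I=\{1,2\}$. In the $\sigma$ system only, replace $W_{ij}$ on the bonds meeting $I$ by $tW_{ij}+\sqrt{1-t^2}\,W'_{ij}$, where $W'$ is an independent copy of $W$. Call the resulting average $\nu_t$, so that $\nu_1=\nu$. Gaussian interpolation gives

$$\frac d{dt}\nu_t(F)=\beta^2\,\nu_t\Big(F\sum_{c,d}\frac1N\sum_{\substack{i<j\\ \{i,j\}\cap I\ne\emptyset}}\sigma^c_i\sigma^c_j\tau^d_i\tau^d_j\Big). \tag{12}$$

The normalized bond sum is bounded and has order one. Gronwall's inequality gives $\nu_t(F)\le C\nu(F)$ for $F\ge0$. Hence, for $F$ of order $l$,

$$\Big|\frac{d^j}{dt^j}\nu_t(F)\Big|\le C\delta_{l+j},\qquad j=0,1,2. \tag{13}$$

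Let $F$ be a monomial in the overlaps, of degree $l$ in the $R_{cd}$. Let $F^-$ be obtained by omitting the sites of $I$ from each overlap. Then $F-F^-$ has order $l+1$.

First take $I=\{1,2\}$. At $t=0$, exchanging sites $1$ and $2$ in the $\sigma$ system alone preserves both the law and $F^-$. By (13) and site symmetry,

$$\begin{aligned}\nu(\sigma_1^a\sigma_1^c\tau_1^b\tau_1^dF)&=\nu(\sigma_2^a\sigma_2^c\tau_1^b\tau_1^dF)+O(\delta_{l+1})\\&=\nu(P_{ac}Q_{db}F)+O(\delta_{l+1}).\end{aligned} \tag{14}$$

Now take $I=\{1\}$ and $F=\Psi R^{m-1}$. Site symmetry gives $\nu(R_{ab}F)=\nu(\sigma_1^a\tau_1^bF)$. Moreover,

$$F=F^-+\frac{m-1}N\,\sigma_1^1\tau_1^1\,\Psi R^{m-2}+(\text{a function of order }m+1).$$

By (14) and (11), the middle term produces the second term of the lemma.

For the remaining contribution put $\varphi(t)=\nu_t(\sigma_1^a\tau_1^bF^-)$. The $\sigma$ system has no field. At $t=0$ we may therefore reverse its first spin in all replicas, together with the couplings $W'_{1j}$. This shows that $\varphi(0)=0$. Taylor's formula and (13) give $\varphi(1)=\varphi'(1)+O(\delta_{m+1})$, and (12) gives

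$$\varphi'(1)=\beta^2\nu\Big(\sum_{c,d}\sigma_1^a\sigma_1^c\tau_1^b\tau_1^d\,R^-_{cd}F^-\Big).$$

Restoring site $1$ and applying (14) yields the first term of the lemma. ∎

### 3.5 Proof of Theorem 1

The odd moments of $R$ vanish by spin reversal. Fix an even $m\ge2$ and an integer $K$. Apply Lemma 3 to the monomials of $(P^k)_{1a}(Q^k)_{b1}$ and sum over $a,b$. Doing this successively for $k=0,\dots,K$ gives

$$\begin{aligned}\nu(R^m)={}&\frac{m-1}N\sum_{k=0}^K\beta^{2k}\nu\big((P^{k+1})_{11}(Q^{k+1})_{11}R^{m-2}\big)\\&+\beta^{2K+2}\nu\big((P^{K+1}RQ^{K+1})_{11}R^{m-1}\big)+o(\delta_m).\end{aligned} \tag{15}$$

Against a function of order $l$, each of the following replacements costs $o(\delta_l)$.

* We may exchange $\beta^k(P^{k+1})_{ab}$ with $A^k_{ab}$, and $\beta^k(Q^{k+1})_{ab}$ with $B^k_{ab}$. This follows from Lemma 1 and (11), since every additional term in a diagonal block of $M^{k+1}$ contains a cross overlap.
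* We may replace $A^k_{11}$ by $w_k(0)$ and $B^k_{11}$ by $w_k(h)$. This follows from Lemma 2 and $\delta_l\ge N^{-l/2}$.

The first line of (15) is therefore $\frac{m-1}N\chi_K\,\nu(R^{m-2})+o(\delta_m)$, where $\chi_K$ is the sum (9) truncated at $k=K$. The second line is

$$\beta^2\sum_{a,b\in\{1,2\}}(-1)^{a+b}\,\nu\big(A^K_{1a}R_{ab}B^K_{b1}R^{m-1}\big)+o(\delta_m),$$

where the sum is an ordinary one. Use $|A^K_{1a}|\le K+2$ and $|R_{ab}R^{m-1}|\le R_{ab}^m+R^m$, and relabel the replicas. The second line is then bounded in absolute value by

$$4\beta^2(K+2)\Big[\nu(|B^K_{11}|R^m)+\nu(|B^K_{12}|R^m)\Big]+o(\delta_m).$$

Lemma 2 controls $B^K_{11}$. To control $B^K_{12}$, apply the first replacement rule to $Q^{K+1}Q^{K+1}=Q^{2K+2}$:

$$\beta\,\nu\Big(\big[(B^K_{11})^2-(B^K_{12})^2\big]R^m\Big)=\nu\big(B^{2K+1}_{11}R^m\big)+o(\delta_m).$$

Since $w_{2K+1}(h)\ge0$, it follows that

$$\nu\big((B^K_{12})^2R^m\big)\le w_K(h)^2\,\nu(R^m)+o(\delta_m).$$

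By Cauchy–Schwarz we arrive at

$$\Big|\nu(R^m)-\frac{m-1}N\chi_K\,\nu(R^{m-2})\Big|\le\theta_K\,\nu(R^m)+o\big(\nu(R^m)+N^{-m/2}\big), \tag{16}$$

with $\theta_K=8\beta^2(K+2)w_K(h)$.

By (5), $w_K(h)\le(K+1)\lambda_h(0)^K$, so $\theta_K\to0$. For large $K$, induction on $m$ in (16) shows that $N^{m/2}\nu(R^m)$ is bounded. Letting $N\to\infty$ and then $K\to\infty$ gives

$$N^{m/2}\nu(R^m)\to(m-1)!!\;\chi^{m/2}.$$

These are the Gaussian moments, and they determine the law. ∎

## 4. Scaling behaviour in a small field

### 4.1 The exponent 8/3 and its amplitude

We now prove Theorem 2. Let $\beta>1$. By (A) and (C), $q_h\to0$ as $h\to0$, and $\operatorname{supp}\mu_h$ contains $[q_h,\eta_0]$ for a fixed $\eta_0>0$ and all small $h\ge0$. On this interval $\Gamma(q)=q$. Differentiating twice with (3) gives

$$\beta^2\,\mathbb E\Phi''^2=1,\qquad x_h(q)=\frac{\mathbb E\Phi'''^2}{2\,\mathbb E\Phi''^3},\qquad q_h\le q<\eta_0. \tag{17}$$

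The second identity holds at first almost everywhere, and then everywhere by right continuity. At $h=0$ the first identity gives $\Phi''(0,0)=1/\beta$.

**The quartic coefficient.** At $h=0$ let $\kappa=-\Phi''''(0,0)$. We claim that $\kappa>0$. Start the diffusion at $y\in(0,1]$. By (3), $\Phi'''\exp(3\beta^2\int_0^q x_0\Phi'')$ is a bounded martingale. Stop it when $Y$ reaches zero, where $\Phi'''$ vanishes. This gives

$$-\Phi'''(0,y)\ge\mathbb E\Big[\frac{2\tanh Y_1}{\cosh^2Y_1};\ Y>0\text{ on }[0,1]\Big].$$

By the reflection principle, $y+\beta\omega$ stays positive and ends in $[1,2]$ with probability at least $cy$. The drift lies in $[0,\beta^2]$ while $Y\ge0$. On that event, therefore, $Y$ stays positive and ends in $[1,2+\beta^2]$. Thus $-\Phi'''(0,y)\ge c'y$, and $\kappa>0$. Put $\gamma=\beta^6\kappa^2/2$.

**The minimal overlap.** Let $u=\Phi'(q_h,\cdot)$ and $s=\beta^2q_h$. The variable $Y=Y_{q_h}$ is Gaussian with mean $\beta h$ and variance $s$. Put $u_j=\mathbb Eu^{(j)}(Y)$. Since $u$ is odd, (A) gives

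$$u_0\sim h,\qquad u_2=O(h),\qquad u_3\to-\kappa .$$

By (B) and (17), $\mathbb Eu(Y)^2=s\,\mathbb Eu'(Y)^2$. The Hermite expansions of the two sides are $\sum_js^ju_j^2/j!$ and $\sum_jj\,s^ju_j^2/j!$. Hence

$$u_0^2=\tfrac12s^2u_2^2+\tfrac13s^3u_3^2+O(s^4),$$

where the remainder is at most $s^4\,\mathbb Eu^{(4)}(Y)^2$. Therefore $h^2\sim\kappa^2s^3/3$, that is,

$$q_h\sim\Big(\frac{3h^2}{2\gamma}\Big)^{1/3}. \tag{18}$$

This is Parisi's $h^{2/3}$ law [16], here at an arbitrary temperature below $T_c$. In the same way, (4) and (17) give

$$1-\lambda_h(0)^2=\beta^2\operatorname{Var}u'(Y)=\beta^2\big(su_2^2+\tfrac12s^2u_3^2+O(s^3)\big)\sim\gamma q_h^2. \tag{19}$$

**The shape of $\lambda_h$.** Let $(h,q)\to0$ with $q\ge q_h$ and $q>0$. Then $Y_q=\beta h+\beta\omega_q+O(q)$, and $h^2=o(q)$ by (18). Also $\Phi'''(q,y)=-(\kappa+o(1))y+O(y^2)$. Thus $\mathbb E\Phi'''^2\sim\kappa^2\beta^2q$ and $\mathbb E\Phi''^3\to\beta^{-3}$, so (17) gives $x_h(q)\sim\gamma q/\beta$.

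The case $h=0$ shows that $\rho$ exists and that $\gamma=\beta\rho$. Combining with (19), and using $\lambda_0(0)=1$, we obtain

$$1-\lambda_h(q)\sim\frac\gamma2\,(q\vee q_h)^2\qquad\text{as }(h,q)\to0, \tag{20}$$

including the case $h=0$.

**The integral.** Outside any fixed square $[0,\eta]^2$, the integrand of (1) stays bounded as $h\to0$. Inside a small square we use (20). Letting $h\to0$ and then $\eta\to0$ gives

$$\chi\sim\frac{16}{\gamma^3}\int_0^\infty\!\!\int_0^\infty\frac{dp\,dq}{\big(p^2+(q\vee q_h)^2\big)^3}=\frac{3\pi}{\gamma^3}\int_0^\infty\frac{dq}{(q\vee q_h)^5}=\frac{15\pi}{4\gamma^3q_h^4}.$$

Substituting (18) proves (2). The strip $q<q_h$ carries four fifths of this amplitude. It lies outside the range of the singular integral quoted in [2].

**The critical point.** For $\beta=1$, (A) gives $\Gamma'<1$ on $(0,1]$. By (B), $\mu_0=\delta_0$ and $\mu_h=\delta_q$, where $q=\mathbb E\tanh^2(h+\omega_q)$. Then $w_k(0)=1$ and $w_k(h)=(1-q)^{k+1}+(k+1)q(1-q)^k$, so (9) gives $\chi=(2-q)/q$. The expansion $\tanh^2y=y^2-\frac23y^4+O(y^6)$ gives $h^2\sim2q^2$. Hence $\chi\sim2\sqrt2/h$. ∎

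### 4.2 The field at which chaos sets in

We now prove Theorem 3, taking $h=h_N\ge0$. The density of the perturbed Gibbs measure with respect to $G_0$ is at most $e^{2\beta hN}=e^{o(N)}$. Lemma 2 at zero field therefore gives

$$B^k_{11}\to w_k:=w_k(0)\quad\text{in probability}. \tag{21}$$

This holds both for the uniform field and for the field $h\epsilon$. Integration by parts gives $\nu(B^1_{11})=\beta(1-\nu(Q_{12}^2))$, and likewise for $A^1_{11}$ and $P_{12}$. The denominator of $r$ thus tends to $\int q^2d\mu_0>0$, and we need only study $\nu(R^2)$.

**Necessity.** Pass to the field $h\epsilon$. Two applications of Jensen's inequality give

$$\mathbb E_\epsilon\,\frac{e^{\beta h\epsilon\cdot\tau}}{\langle e^{\beta h\epsilon\cdot\sigma}\rangle}\ge\exp\big(-\mathbb E_\epsilon\log\langle e^{\beta h\epsilon\cdot\sigma}\rangle\big)\ge(\cosh\beta h)^{-N}.$$

Hence $\nu(R^2)\ge e^{-\beta^2Nh^2/2}\,\nu(P_{12}^2)$, and $r\to0$ forces $Nh^2\to\infty$.

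**Sufficiency.** Suppose that $Nh^2\to\infty$. By (6) it is enough to show that $R'\to0$ for the two systems with fields $h\epsilon$ and $h\epsilon'$. Write $B^k,B'^k$ for the forms $T^k$ within these systems, and $D^k_{ab}=\tau^a\cdot U_k(W)\tau'^b/N$ for the forms between them. We write $\simeq$ when a difference tends to zero in probability. All moments of these variables are bounded, so the convergence also holds in every $L^p$.

We first show that $D^k$ has no thermal fluctuations in the limit. Fix $W,\epsilon',\tau'^1$. Put $v=U_k(W)\tau'^1$, $X=v\cdot\tau/N$ and $L=\|U_k(W)\|$. As a function of $\epsilon\in[-1,1]^N$, the average $\langle X\rangle$ satisfies

$$\partial_i\langle X\rangle=\beta h\big(\langle X\tau_i\rangle-\langle X\rangle\langle\tau_i\rangle\big),\qquad|\partial_i^2\langle X\rangle|\le Ch^2L.$$

Therefore $\mathbb E_\epsilon[\epsilon_i\langle X\rangle]=\mathbb E_\epsilon\partial_i\langle X\rangle+O(h^2L)$. Multiply by $v_i/N$ and sum over $i$. Since $\mathbb E_\epsilon|v\cdot\epsilon|/N\le L/\sqrt N$,

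$$\mathbb E_\epsilon\big[\langle X^2\rangle-\langle X\rangle^2\big]\le CL^2\Big(\frac1{h\sqrt N}+h\Big).$$

The same argument applies to the other system, so $D^k_{ab}\simeq D^k_{11}$.

Let $\mathcal F$ be generated by $\epsilon,\epsilon',\tau^1,\tau'^1$. Given $\mathcal F$, the law of $W$ has the form (10) with two linear terms and two partition functions. It is again uniformly log-concave. Hence

$$D^k_{ab}\simeq d_k:=\nu(D^k_{11}\mid\mathcal F). \tag{22}$$

Define also $c_k=\frac\beta2\,\nu(2w_k-B^k_{12}-B'^k_{12}\mid\mathcal F)$.

Identity (8) is uniform in $f$, so it holds in $L^1$ for conditional expectations given $\mathcal F$. Take its endpoints to be $\tau^1$ and $\tau'^1$. The replica sum is

$$B^j_{11}D^k_{11}-B^j_{12}D^k_{21}+D^j_{11}B'^k_{11}-D^j_{12}B'^k_{21}.$$

Using (21) and (22), and symmetrizing in $j,k$, we get $d_{j+k+1}\simeq c_jd_k+c_kd_j$.

Next take both endpoints to be $\tau^1$, with $j=k$. The contribution $(D^k_{11})^2-(D^k_{12})^2$ vanishes in the limit by (22). This leaves

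$$w_{2k+1}\simeq\beta\,\nu\big(w_k^2-(B^k_{12})^2\mid\mathcal F\big)\le2\beta w_k\,\nu\big(w_k-B^k_{12}\mid\mathcal F\big),$$

and the same holds for $B'$. Finally, Cauchy–Schwarz and the identity $U_k^2=\sum_{j=0}^kU_{2j}$ give $(D^k_{11})^2\le\sum_{j=0}^kB^{2j}_{11}$.

The sequences $(c_k,d_k)_{k\ge0}$ are tight. Every subsequential limit in law satisfies, almost surely,

$$d_{j+k+1}=c_jd_k+c_kd_j,\qquad2w_kc_k\ge w_{2k+1},\qquad d_k^2\le\sum_{j=0}^kw_{2j}. \tag{23}$$

By (20) at $h=0$, $w_k$ is of exact order $\sqrt k$. The third relation then gives $d_k=o(k)$. The first relation, with $j=0$ and $j=1$, gives $d_1=2c_0d_0$ and

$$d_{k+2}=2c_0\,d_{k+1}+(c_1-2c_0^2)\,d_k .$$

For $k\ge2$, a solution of this recurrence has the form $C_1z_1^k+C_2z_2^k$ or $(C_1+C_2k)z^k$. Such a sequence is bounded if it is $o(k)$. So $(d_k)$ is bounded.

On the other hand, the first two relations in (23), with $j=k$, give $|d_{2k+1}|/w_{2k+1}\ge|d_k|/w_k$. Since $w_0=1$, we get $|d_k|\ge w_k|d_0|$ for $k=2^n-1$. As $w_k\to\infty$, this forces $d_0=0$. But $d_0$ is the limit of $R'$, and the proof is complete. ∎

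## 5. Conclusion

For the overlap between zero field and a fixed field, the Gaussian approximation of replica theory is exact at every positive temperature. This includes the region where both systems have full replica symmetry breaking. The exponent $8/3$ holds in the whole spin-glass phase, and its amplitude depends only on $\beta$ times the density of the zero-field Parisi measure at the origin.

That exponent does not locate the onset of chaos. At fixed small $h$ the chaos parameter decays like $1/(Nh^{8/3})$, yet it already tends to zero once $h\gg N^{-1/2}$, far below $N^{-3/8}$. No single scaling variable describes both regimes.

We have not determined the decay of $r$ between these two regimes, which would require a version of (16) uniform in $h$. Our arguments also concern the SK model only, and they leave open the proposals of [2] for finite dimensions.
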